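\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\RR}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inte}{int}

\title{Handlebodies and Spheres to Infinity in Complete Manifolds\\
with Nonnegative Intermediate Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $M^n$ be a complete noncompact Riemannian manifold. Positive sectional
curvature forces $M$ to be diffeomorphic to $\RR^n$ \cite{GrMy}. Positive Ricci
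curvature is far weaker, and even allows an infinitely generated fundamental
group \cite{WuYan} (see also \cite{BNS}). It does impose restrictions in
dimension one and codimension one. Sormani proved that every loop can be moved
out to infinity \cite{So}, and Shen and Sormani deduced that
$H_{n-1}(M;\mathbb Z)=0$ \cite{ShSo}.

The conditions $\Ric_k>0$, for $1\le k\le n-1$, interpolate between these two
cases. One expects them to kill all homology in degrees $\ge k$ and to let
spheres of dimension $\le n-k$ move out to infinity. Shen obtained the
corresponding Morse theory when the Busemann function is proper \cite{Shen},
following work of Wu \cite{Wu} and Sha \cite{Sha}. But properness can fail
\cite{PanWei}, even for $k=2$ (examples of Xue, described in
\cite[Section 1.4]{ChMa}). Two recent results avoid this hypothesis. Reiser and
Zarei showed that $\Ric_k\ge0$ and Euclidean volume growth kill the homology in
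degrees $\ge k+1$, and they left degree $k$ open \cite{ReZa}. For $k=2$, Chen
and Ma showed that $M$ is exhausted by $1$-handlebodies unless its volume growth
is $O(R^{n-2})$ \cite{ChMa}.

In this paper we find the sharp volume threshold for every $k$. If $\Ric_k\ge0$
and the volume growth is not $O(R^{n-k})$, then $M$ is exhausted by handlebodies
whose handles have index less than $k$ [Theorem~\ref{growth}]. This settles the
degree left open in \cite{ReZa}, under the weakest possible growth assumption.
The result comes from a local estimate for arbitrary compact sets, whose
constant depends only on $n$ [Theorem~\ref{tube}]. That estimate also bounds
the filling radius of $k$-cycles.

We then carry the theorems of Sormani and Shen--Sormani into codimension two,
with no hypothesis other than curvature. If $\Ric_{n-2}>0$, then $H_{n-2}(M)=0$,
two-spheres move out to infinity, and the fundamental group at infinity is
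\emph{isomorphic} to $\pi_1(M)$ [Theorem~\ref{positive},
Corollary~\ref{codimtwo}]. We do not prove the expected statement in full. It
remains open when $2\le k\le n-3$ and the volume growth is faster than quadratic
but $O(R^{n-k})$.

The closest earlier work is \cite{ChMa}, and we take three ideas from it: the
splitting of the second variation used in Lemma~\ref{sub}, the comparison with a
heat kernel of lower dimension, and the argument for
Proposition~\ref{quadratic}. Chen and Ma minimize a functional over compact sets
and find two tangent directions on the minimizer by a topological argument about
arcs. We use no minimizer and no tangent directions. Instead we follow the set
of points at which an $(n-k)$-dimensional Gaussian fits below a solution of the
heat equation on $M$. This set can lose only handles of index less than $k$, and
volume growth makes it disappear.

Section 1 contains the definitions, statements and examples. Section 2 proves
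the Handle Theorem, which involves no curvature. Section 3 applies it under
lower bounds on $\Ric_k$, and Section 4 draws the topological consequences.

\section{Statements}

Throughout, $M^n$ is a complete connected Riemannian manifold without boundary,
and $1\le k\le n-1$. We write $\Ric_k\ge c$ if
$\sum_{i=1}^k\sec(v,e_i)\ge c$ for all orthonormal vectors $v,e_1,\dots,e_k$. By
averaging, $\Ric_k\ge k\kappa$ implies $\Ric_j\ge j\kappa$ for all $j\ge k$. In
particular it implies $\Ric\ge(n-1)\kappa$.

Let $V(p,r)=\vol B_r(p)$, and let $V(r)=V(o,r)$ for a fixed point $o$. The open
$r$-neighborhood of a set $K$ is $N_r(K)$. For a subspace $P\subset T_xM$, we
write $\tr_P$ for the trace over $P$, and $\nabla_P\phi$ for the projection of
$\nabla\phi$ to $P$.

\begin{definition}
A \emph{$j$-handlebody} in $M$ is a compact $n$-dimensional submanifold with
smooth boundary which is built from the empty set by attaching handles of index
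at most $j$. It may be disconnected or empty. It \emph{encloses} a set $K$ if
$K$ lies in its interior. We say that $M$ is \emph{exhausted by
$j$-handlebodies} if every compact set is enclosed by one.
\end{definition}

Our main estimate is the following. Here $M$ may be compact.

\begin{theorem}[Tube Theorem]\label{tube}
There is $\varepsilon(n)>0$ with the following property. Let $0<\rho\le R$, and
suppose that $\Ric_k\ge-k/R^2$ on $M$. If a nonempty compact set $K\subset M$
satisfies
\[
\frac{\vol N_\rho(K)}{\rho^{n-k}}
<\varepsilon(n)\,\min_{p\in K}\frac{V(p,R)}{R^{n-k}},
\]
then $K$ is enclosed by a $(k-1)$-handlebody contained in $N_R(K)$.
\end{theorem}

\begin{theorem}\label{growth}
If $\Ric_k\ge0$ and $\limsup_{R\to\infty}V(R)/R^{n-k}=\infty$, then $M$ is
exhausted by $(k-1)$-handlebodies.
\end{theorem}

For $k=2$, Theorem~\ref{growth} is due to Chen and Ma
\cite[Theorem 1.4]{ChMa}.

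\begin{example}
The product $S^k\times\RR^{n-k}$ has nonnegative sectional curvature, volume
growth of order $n-k$, and $H_k\neq0$. So the growth hypothesis cannot be
weakened. For $k\ge2$, the product $S^{k-1}\times\RR^{n-k+1}$ satisfies the
hypotheses and has $H_{k-1}\ne0$. So the index $k-1$ cannot be lowered.
\end{example}

\begin{theorem}\label{positive}
Let $M$ be noncompact, with $\Ric_k\ge0$ everywhere and $\Ric_k>0$ outside a
compact set. Suppose that $k\ge n-2$, or that
$\liminf_{R\to\infty}V(R)/R^2<\infty$. Then $M$ is exhausted by
$(k-1)$-handlebodies.
\end{theorem}

For $n=4$ and $k=2$, compare \cite[Theorem 1.5 and Corollary 1.6]{ChMa}.

\begin{example}
Give $\RR^2$ and $\RR^3$ paraboloid metrics. For $n\ge4$, the product
$S^{n-2}\times\RR^2$ has $\Ric>0$ and $H_{n-2}\ne0$. It is simply connected, but
its fundamental group at infinity is $\mathbb Z$. Thus our conclusions for
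$\Ric_{n-2}>0$ fail for $\Ric_{n-1}>0$. For $n\ge6$, the product
$S^{n-3}\times\RR^3$ has $\Ric_{n-2}>0$ and $H_{n-3}\ne0$, so handles of index
$n-3$ are needed.
\end{example}

The next definition is the loops to infinity property of \cite{So} when $i=1$.

\begin{definition}
A noncompact $M$ has the \emph{$i$-spheres to infinity property} if the
following holds. For every ray $\gamma$, every
$\alpha\in\pi_i(M,\gamma(0))$ and every compact set $K$, there is $r>0$ such that
the transport of $\alpha$ along $\gamma$ to $\gamma(r)$ has a representative in
$M\setminus K$.
\end{definition}

In Section 4 we show that an exhaustion by $(k-1)$-handlebodies gives this
property for $1\le i\le n-k$, and gives $H_i(M)=0$ for $i\ge k$.

All our handlebodies come from one construction. Its input is a strict
subsolution, in a barrier sense, of the level set equation for $k$-dimensional
mean curvature flow introduced by Ambrosio and Soner \cite{AmSo}. Gradients and
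Hessians are always taken in the space variable.

\begin{definition}\label{defsub}
Let $D\subset M$ be compact and let $I=[t_0,t_1]$. A continuous function
$\psi:M\times I\to\RR$ is a \emph{$k$-subsolution on $D\times I$} if there are
$r,\eta,\Lambda>0$ as follows. For each $z=(x,t)\in D\times I$ there is a smooth
function $\phi_z\le\psi$ on $B_r(x)\times I$ with $\phi_z(z)=\psi(z)$. The $C^3$
norms of the $\phi_z$ are bounded independently of $z$, and at the point $z$,
\begin{equation}\label{subeq}
\partial_t\phi_z+\eta\le\tr_P\Hess\phi_z+\Lambda|\nabla_P\phi_z|^2
\qquad\text{for every $k$-plane }P\subset T_xM.
\end{equation}
\end{definition}

\begin{theorem}[Handle Theorem]\label{handle}
Let $\psi$ be a $k$-subsolution on $D\times I$ which is positive on
$\partial D\times I$ and on $D\times\{t_1\}$. Let $K\subset D$ be a compact set
on which $\psi(\cdot,t_0)<0$. Then $K$ is enclosed by a $(k-1)$-handlebody
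contained in $\inte D$.
\end{theorem}

\section{Proof of the Handle Theorem}

No curvature assumption is made in this section. Call a compact set
\emph{good} if it is enclosed by a $(k-1)$-handlebody in $\inte D$. Compact
subsets of good sets are good. So are their images under isotopies compactly
supported in $\inte D$. The following lemma extends \cite[Lemma 2.1]{ChMa} from
arcs to discs.

\begin{lemma}\label{disc}
Let $\Omega$ be a good domain with smooth boundary. Let
$\Omega'\subset\inte D$ be obtained from $\Omega$ by attaching a handle of index
$j\le k-1$. Then $\Omega'$ is good.
\end{lemma}

\begin{proof}
Let $H\subset\inte D$ be a $(k-1)$-handlebody enclosing $\Omega$, and let $E$ be
the core disc of the handle, so that $\partial E\subset\inte H$. Move
$\partial H$ slightly to make it transverse to $E$. Then $E'=E\setminus\inte H$
is a compact $j$-manifold with $\partial E'=E'\cap\partial H$.

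Let $H'$ be the union of $H$ with a thin closed tubular neighborhood of $E'$,
with corners rounded. Choose a handle decomposition of $E'$ relative to
$\partial E'$. The normal disc bundle is trivial over each handle, so each
$i$-handle of $E'$ thickens to an $n$-dimensional $i$-handle. Thus $H'$ is
obtained from $H$ by attaching handles of index at most $j$. It encloses
$\Omega\cup E$. Finally, an isotopy carries $\Omega'$ into any given
neighborhood of $\Omega\cup E$.
\end{proof}

Next we smooth $\psi$. The method is the regularized maximum familiar from
complex analysis; compare the smoothing of $k$-convex functions in \cite{Wu}.

\begin{lemma}\label{smooth}
Let $\psi$ be a $k$-subsolution on $D\times I$. Then $\Psi=e^{\Lambda\psi}$ is a
uniform limit on $D\times I$ of smooth functions $F$ satisfying
\begin{equation}\label{Feq}
\partial_tF<\tr_P\Hess F\qquad\text{on $D\times I$, for all $k$-planes }P.
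\end{equation}
\end{lemma}

\begin{proof}
By (\ref{subeq}), at the point $z$ we have
\[
(\tr_P\Hess-\partial_t)e^{\Lambda\phi_z}
=\Lambda e^{\Lambda\phi_z}
\big(\tr_P\Hess\phi_z+\Lambda|\nabla_P\phi_z|^2-\partial_t\phi_z\big)
\ge\Lambda\eta\min_{D\times I}\Psi .
\]
Give $M\times I$ the product metric. By the uniform $C^3$ bound, there are
$r',\epsilon>0$, independent of $z$, such that
\[
\Phi_z=e^{\Lambda\phi_z}-\epsilon\,d(z,\cdot)^2
\]
is smooth and satisfies the inequality in (\ref{Feq}) throughout $B_{r'}(z)$. We
have $\Phi_z\le\Psi$ there, and $\Phi_z\le\Psi-\epsilon r'^2/4$ outside
$B_{r'/2}(z)$.

Let $0<\delta<\epsilon r'^2/16$. Choose finitely many points $z_i$ such that, at
each point of $D\times I$, some $\Phi_{z_i}$ is defined and exceeds
$\Psi-\delta$. Let $\beta$ be a smooth even probability density supported in
$[-1,1]$, and put
\[
\mu(a_1,\dots,a_l)=\int_{\RR^l}\max_i(a_i+\delta s_i)\prod_i\beta(s_i)\,ds .
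\]
This function is smooth and convex, and lies between $\max a_i$ and
$\max a_i+\delta$. Its partial derivatives $\mu_i$ are nonnegative and sum to
one. It is unchanged if we omit an entry which is more than $2\delta$ below the
largest.

At each point let $F$ be $\mu$ applied to those $\Phi_{z_i}$ which are defined
there. Outside $B_{r'/2}(z_i)$ the entry $\Phi_{z_i}$ may be omitted, so $F$ is
smooth. Also $|F-\Psi|\le\delta$. Since
$\partial_tF=\sum\mu_i\,\partial_t\Phi_{z_i}$ and
$\Hess F\ge\sum\mu_i\Hess\Phi_{z_i}$, we obtain (\ref{Feq}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{handle}]
Lemma~\ref{smooth} gives a smooth $F$ satisfying (\ref{Feq}), with $F>1$ on
$(\partial D\times I)\cup(D\times\{t_1\})$ and $F<1$ on $K\times\{t_0\}$. These
conditions are open in the $C^2$ topology.

Call $(x,t)$ \emph{critical} if $F(x,t)=1$ and $\nabla F(x,t)=0$. After a small
perturbation of $F$, the section $(F-1,\nabla F)$ of $\RR\oplus TM$ over
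$\inte D\times I$ is transverse to zero and has no zeros at time $t_0$. There
are then finitely many critical points. Transversality says that at each of them
$\partial_tF\ne0$ and $\Hess F$ is nondegenerate. By adding small bump functions
we may also assume that they occur at different times.

Let $\Omega_t=\{x\in D:F(x,t)\le1\}$. This is a compact subset of $\inte D$. We
have $K\subset\Omega_{t_0}$, and $\Omega_{t_1}$ is empty, hence good. We show
that $\Omega_t$ stays good as $t$ decreases.

On an interval with no critical times, the $\Omega_t$ are smooth domains which
move by an isotopy. Near a critical point $(x_*,t_*)$, the level set $F=1$ is a
graph $t=g(x)$, where
\[
\nabla g(x_*)=0,\qquad \Hess g(x_*)=-\Hess F/\partial_tF .
\]
Let $t_-<t_*<t_+$ be close to $t_*$, and suppose that $\Omega_{t_+}$ is good.

If $\partial_tF(x_*,t_*)<0$, then $\Omega_t=\{g\le t\}$ near $x_*$. Up to
isotopy, $\Omega_{t_+}$ is then $\Omega_{t_-}$ with a handle attached. So
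$\Omega_{t_-}$ is isotopic to a subset of a good set, and is good.

If $\partial_tF(x_*,t_*)>0$, then $\Omega_t=\{-g\le-t\}$ near $x_*$. Up to
isotopy, $\Omega_{t_-}$ is $\Omega_{t_+}$ with a handle attached whose index is
that of $\Hess F$. By (\ref{Feq}), $\Hess F$ has positive trace on every
$k$-plane, so this index is at most $k-1$. By Lemma~\ref{disc}, $\Omega_{t_-}$
is good.

Hence $\Omega_{t_0}$ is good, and so is $K$.
\end{proof}

\section{Lower Bounds on Intermediate Ricci Curvature}

For a geodesic $\sigma$ and a vector $\xi$ at $\sigma(0)$, let $\xi_s$ be the
parallel translate of $\xi$ to $\sigma(s)$. Define a quadratic form on
$T_{\sigma(0)}M$ by
\[
\cR_s(\xi)=\langle R(\xi_s,\sigma'(s))\sigma'(s),\xi_s\rangle .
\]
Its full trace is $\Ric(\sigma'(s),\sigma'(s))$. A bound on $\Ric_k$ controls its
trace on $k$-planes perpendicular to $\sigma'(0)$. The next lemma treats the
other planes.

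\begin{lemma}\label{tilt}
Suppose that $\Ric_k\ge c$ and $|\sec|\le B$ at $\sigma(s)$. Let $P$ be a
$k$-plane at $\sigma(0)$, and let $\pi_P$ be the projection to $P$. Then
\[
\tr_P\cR_s\ge c\,|\sigma'|^2-B\,|\pi_P\sigma'(0)|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $v=\sigma'(0)$ is a unit vector. There are orthonormal
vectors $e_1,\dots,e_k$ perpendicular to $v$, and an angle $\vartheta$, such that
$P$ is spanned by $e_1,\dots,e_{k-1}$ and $\cos\vartheta\,e_k+\sin\vartheta\,v$.
Then $|\pi_Pv|^2=\sin^2\vartheta$ and
$\tr_P\cR_s=\sum_{i=1}^k\cR_s(e_i)-\sin^2\vartheta\,\cR_s(e_k)$.
\end{proof}

The bound $B$ will come from compactness. It affects only the auxiliary
constants in Definition~\ref{defsub}, which do not appear in the conclusion of
the Handle Theorem.

We now come to the main construction. Put $m=n-k$.

\begin{lemma}\label{sub}
Suppose that $\Ric_k\ge-k$. Let $h$ be a smooth solution of
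$\partial_th=\Delta h$ on $M\times I$ with $\inf h>0$. Let $\tau:I\to(0,\infty)$
solve $\tau'=1-2n\tau$, and define
\[
G(x,y,t)=e^{-n^2t}\,\tau^{-m/2}\exp\Big(-\frac{d(x,y)^2}{4\tau}\Big),\qquad
\psi(x,t)=\sup_{y\in M}\,\log\frac{G(x,y,t)}{h(y,t)} .
\]
Then $\psi$ is a $k$-subsolution on $D\times I$ for every compact $D$.
\end{lemma}

\begin{proof}
Put $w=-\log h$, $\lambda=1/(4\tau)$ and $\alpha=\frac m2\log\tau+n^2t$. Then
\[
\psi(x,t)=\sup_y\big(w(y,t)-\lambda(t)\,d(x,y)^2\big)-\alpha(t),
\]
and direct computation gives
\begin{equation}\label{odes}
\partial_tw=\Delta w-|\nabla w|^2,\qquad
\lambda'+4\lambda^2=2n\lambda,\qquad
\alpha'=2m\lambda+kn .
\end{equation}
The function $w$ is bounded above. Comparing with $y=x$, we see that the
supremum is attained, and that all maximizers stay in a fixed compact set when
$x$ does. In particular $\psi$ is continuous.

Fix $z=(x,t)\in D\times I$ and a maximizer $y$. Let $\sigma:[0,1]\to M$ be a
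minimal geodesic from $x$ to $y$, possibly constant, and let $d$ be its length.
All these geodesics lie in one compact set, on which $|\sec|\le B$ for some
$B>0$. For $\xi\in T_xM$ define the energies
\[
E_0(\xi)=\int_0^1\Big|\frac{d}{ds}\exp_{\sigma(s)}(\xi_s)\Big|^2ds,\qquad
E_1(\xi)=\int_0^1\Big|\frac{d}{ds}\exp_{\sigma(s)}(s\,\xi_s)\Big|^2ds .
\]
The first variation moves both ends of $\sigma$, and the second moves only $y$.
Both functions are smooth, and
\[
E_0(\xi)\ge d(\exp_x\xi,\exp_y\xi_1)^2,\qquad E_1(\xi)\ge d(x,\exp_y\xi_1)^2 .
\]
The variation formulas for energy give
\begin{align}
E_0(\xi)&=d^2-\int_0^1\cR_s(\xi)\,ds+O(|\xi|^3),\label{E0}\\
E_1(\xi)&=d^2+2\langle\xi,\sigma'(0)\rangle+|\xi|^2
-\int_0^1s^2\cR_s(\xi)\,ds+O(|\xi|^3).\label{E1}
\end{align}

Since $y$ is a maximizer, $w(\exp_y\xi_1,t)-\lambda E_1(\xi)$ has a maximum at
$\xi=0$. By (\ref{E1}), at $(y,t)$ we have
\begin{equation}\label{aty}
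\nabla w=2\lambda\sigma'(1),\qquad
\Hess w(\xi_1,\xi_1)\le2\lambda\Big(|\xi|^2-\int_0^1s^2\cR_s(\xi)\,ds\Big).
\end{equation}

For small $\xi$ and $t'\in I$, define
\[
\phi_z(\exp_x\xi,t')=w(\exp_y\xi_1,t')-\lambda(t')E_0(\xi)-\alpha(t').
\]
Then $\phi_z\le\psi$, with equality at $z$. This function depends smoothly on
$\sigma'(0)$, which ranges over a relatively compact subset of $TM$. So the
$\phi_z$ are defined on balls of a fixed radius and have uniformly bounded $C^3$
norms. By (\ref{odes}), (\ref{E0}) and (\ref{aty}), at $z$ we have
\begin{align*}
\nabla\phi_z&=2\lambda\sigma'(0),\\
\Hess\phi_z(\xi,\xi)&=\Hess w(\xi_1,\xi_1)+2\lambda\int_0^1\cR_s(\xi)\,ds,\\
\partial_t\phi_z&=\Delta w-(4\lambda^2+\lambda')d^2-\alpha'
=\Delta w-2n\lambda d^2-2m\lambda-kn .
\end{align*}

Let $P\subset T_xM$ be a $k$-plane. In $\partial_t\phi_z-\tr_P\Hess\phi_z$, the
part of $\Delta w$ along the parallel translate of $P$ cancels. We estimate the
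remaining $m$ directions by (\ref{aty}). This contributes $2m\lambda$, which
cancels as well, and leaves
\begin{align*}
\partial_t\phi_z-\tr_P\Hess\phi_z
&\le-kn-2n\lambda d^2
-2\lambda\int_0^1\big(s^2\tr_{P^\perp}\cR_s+\tr_P\cR_s\big)\,ds\\
&=-kn-2n\lambda d^2
-2\lambda\int_0^1\big(s^2\Ric(\sigma',\sigma')+(1-s^2)\tr_P\cR_s\big)\,ds .
\end{align*}
By Lemma~\ref{tilt}, the last integrand is at least
$-(n-1)d^2-B|\pi_P\sigma'(0)|^2$. Therefore
\[
\partial_t\phi_z-\tr_P\Hess\phi_z\le-kn+2\lambda B\,|\pi_P\sigma'(0)|^2
=-kn+2\tau B\,|\nabla_P\phi_z|^2 .
\]
This is (\ref{subeq}), with $\eta=kn$ and $\Lambda=2B\max_I\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tube}]
Rescale so that $R=1$. Then $\Ric\ge-(n-1)$. Let $H(p,y,t)$ be the heat kernel.
By the Li--Yau estimates \cite{LiYau} (see also \cite{SC}) and the
Bishop--Gromov inequality, there is $a=a(n)\ge1$ such that for all $p,y\in M$
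and $t,r\in(0,1]$,
\begin{gather}
\frac{e^{-a\,d(p,y)^2/t}}{a\,V(p,\sqrt t)}\le H(p,y,t)
\le\frac{a\,e^{-d(p,y)^2/(at)}}{V(p,\sqrt t)},\label{LY}\\
V(p,r)\ge r^nV(p,1)/a,\qquad V(p,r)\le a\,V(p,r/2).\label{BG}
\end{gather}
Put
\[
v=\min_{p\in K}V(p,1),\qquad \theta=\frac{\vol N_\rho(K)}{\rho^m\,v},\qquad
T=\frac1{4n^2}.
\]
The hypothesis is $\theta<\varepsilon(n)$. By (\ref{BG}), $\theta\ge\rho^k/a$. So
$\rho^2<T$ if $\varepsilon(n)$ is small enough. Let $I=[\rho^2,T]$, and let
$\tau$ solve $\tau'=1-2n\tau$ with $\tau(\rho^2)=\rho^2/(8a)$. Then
$0<\tau\le t$ on $I$.

Choose a maximal set of points $p_1,\dots,p_l\in K$ at mutual distances at least
$\rho$. The balls $B_\rho(p_i)$ cover $K$, and the balls $B_{\rho/2}(p_i)$ are
disjoint. Hence
\begin{equation}\label{sum}
\sum_iV(p_i,\rho)\le a\vol N_\rho(K)=a\,\theta\rho^mv .
\end{equation}
With $A=2ae^{2a}(8a)^{n/2}$, define
\[
h(y,t)=\frac14T^{-m/2}+A\rho^{-m}\sum_iV(p_i,\rho)\,H(p_i,y,t).
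\]
Let $G$ and $\psi$ be as in Lemma~\ref{sub}, and let
$D=\{x:d(x,K)\le1/2\}$. We check the sign conditions of the Handle Theorem.

Let $x\in K$, and choose $i$ with $d(x,p_i)<\rho$. For every $y$ we have
$d(p_i,y)^2\le2d(x,y)^2+2\rho^2$. The lower bound in (\ref{LY}) then gives
\[
h(y,\rho^2)\ge\frac{A}{ae^{2a}}\,\rho^{-m}e^{-2a\,d(x,y)^2/\rho^2}
\ge2\,G(x,y,\rho^2).
\]
So $\psi(\cdot,\rho^2)\le-\log2$ on $K$.

For any $(x,t)\in M\times I$, the upper bound in (\ref{LY}), together with
(\ref{BG}) and (\ref{sum}), gives
\[
t^{m/2}h(x,t)\le\frac14+Aa^3\theta\;t^{-k/2}e^{-d(x,K)^2/(at)} .
\]
The factor $t^{-k/2}e^{-d(x,K)^2/(at)}$ is bounded by a constant depending only
on $n$ if $t=T$, and also if $d(x,K)=1/2$. So for small $\varepsilon(n)$ we have
$t^{m/2}h(x,t)\le1/2$ in both cases. On the other hand
\[
t^{m/2}G(x,x,t)\ge e^{-n^2T}=e^{-1/4}>\tfrac12 .
\]
Taking $y=x$ in the definition of $\psi$, we find that $\psi>0$ on
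$D\times\{T\}$ and on $\partial D\times I$. Lemma~\ref{sub} and
Theorem~\ref{handle} now give a $(k-1)$-handlebody in $D\subset N_1(K)$ which
encloses $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
Let $K\subset B_r(o)$ be compact and nonempty. For $p\in K$ and $R>r$ we have
$V(p,R)\ge V(R-r)$. So the hypothesis of Theorem~\ref{tube} holds with $\rho=1$
and a suitable large $R$.
\end{proof}

We turn to manifolds of slow volume growth. Let $M$ be noncompact with
$\Ric\ge0$, and put $f_q=d(o,q)-d(\cdot,q)$. By Laplacian comparison,
\begin{equation}\label{lap}
\int\langle\nabla f_q,\nabla\zeta\rangle\le\int\frac{n\,\zeta}{d(\cdot,q)}
\end{equation}
for all Lipschitz $\zeta\ge0$ with compact support in $M\setminus\{q\}$.

A \emph{horofunction} is a locally uniform limit $f$ of functions $f_{q_i}$ with
$q_i\to\infty$. It is $1$-Lipschitz and vanishes at $o$. From each point $x$, a
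limit of segments to the $q_i$ is a ray $\gamma$ with $f(\gamma(s))=f(x)+s$.
Hence $|\nabla f|=1$ almost everywhere. Passing to the limit in (\ref{lap})
gives
\begin{equation}\label{lap2}
\int\langle\nabla f,\nabla\zeta\rangle\le0
\end{equation}
for all compactly supported Lipschitz $\zeta\ge0$. The horofunctions form a
compact family, so they have a pointwise maximum $b$, which is $1$-Lipschitz.

The next proposition is a variant of \cite[Theorem 1.10]{ChMa}. We include a
proof, following the strategy of that paper.

\begin{proposition}\label{quadratic}
Let $M$ be noncompact with $\Ric\ge0$. If $R_i\to\infty$ and $V(R_i)/R_i^2$ is
bounded, then $\min_{d(o,\cdot)=R_i}b\to\infty$.
\end{proposition}

\begin{proof}
Suppose not. After passing to a subsequence, there are points $q_i$ with
$d(o,q_i)=R_i$ and $b(q_i)\le c$, such that $f_{q_i}$ converges to a horofunction
$f$. Choose positive $\delta_i\to0$ with $|f_{q_i}-f|\le\delta_i$ on $B_1(o)$.
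Take $i$ large and drop the index. Constants $C$ below do not depend on $i$. Put
\[
s=f_q+f,\qquad u=f_q-f .
\]
Almost everywhere,
\begin{equation}\label{orth}
\langle\nabla s,\nabla u\rangle=0,\qquad|\nabla s|^2+|\nabla u|^2=4 .
\end{equation}

Let $E=\{|u|\le2\delta,\ s\ge-R\}$. Since $s=2f_q-u$, on $E$ we have $s\le3R$ and
$d(\cdot,q)\le2R$. So $E$ is compact and lies within distance $3R$ of $o$. Since
$u$ is $2$-Lipschitz and $u(q)\ge R-c$, we also have $d(\cdot,q)\ge R/3$ on $E$.

We first estimate $\nabla u$. Let $\bar u=\max(-2\delta,\min(u,2\delta))$. Apply
(\ref{lap}) to $\zeta(2\delta+\bar u)$, apply (\ref{lap2}) to
$\zeta(2\delta-\bar u)$, and add. This gives
\[
\int_{\{|u|\le2\delta\}}\zeta\,|\nabla u|^2
\le4\delta\int\Big(|\nabla\zeta|+\frac{n\,\zeta}{d(\cdot,q)}\Big).
\]
We use two cutoffs with values in $[0,1]$. The first is fixed and equals one on
$B_1(o)$. The second equals one on $E$, vanishes on $B_{R/6}(q)$ and outside
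$B_{4R}(o)$, and has $|\nabla\zeta|\le6/R$. Since $V(4R)\le4^nV(R)\le CR^2$, we
get
\begin{equation}\label{uest}
\int_{B_1(o)}|\nabla u|^2\le C\delta,\qquad\int_E|\nabla u|^2\le C\delta R .
\end{equation}

We next estimate $\nabla s$. Let $\varphi:\RR\to[0,1]$ be Lipschitz, equal to one
on $[-\delta,\delta]$ and to zero outside $(-2\delta,2\delta)$. Let $\chi\ge0$ be
locally Lipschitz and vanish on $(-\infty,-R]$. Then $\varphi(u)\chi(s)$ is
supported in $E$. Use it in (\ref{lap}) and (\ref{lap2}), and add. By
(\ref{orth}) the derivative of $\varphi$ drops out, so
\begin{equation}\label{sest}
\int\varphi(u)\chi'(s)|\nabla s|^2\le\frac{3n}R\int\varphi(u)\chi(s).
\end{equation}
First take $\chi(s)=(1+s/R)_+^{12n}$. On $E$ we have $\chi\le4^{12n}$ and
$\chi'\ge3n\chi/R$. Thus $\int\varphi\chi|\nabla s|^2\le\int\varphi\chi$. By
(\ref{orth}) and (\ref{uest}),
\[
3\int\varphi\chi\le\int\varphi\chi\,|\nabla u|^2\le C\delta R .
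\]
Since $\chi\ge2^{-12n}$ where $s\ge-2$, it follows that
$\int_{\{s\ge-2\}}\varphi(u)\le C\delta R$.

Now take $\chi(s)=\min((s+2)_+,4)$ in (\ref{sest}). On $B_1(o)$ we have $|s|<2$
and $\varphi(u)=1$, so
\[
\int_{B_1(o)}|\nabla s|^2\le\frac{12n}{R}\int_{\{s\ge-2\}}\varphi(u)\le C\delta .
\]
With (\ref{orth}) and (\ref{uest}) this gives $4V(1)\le C\delta_i$, which is false
for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{positive}]
If $k\ge n-2$ and $V(R)/R^2\to\infty$, then Theorem~\ref{growth} applies. So we
may assume that $\liminf V(R)/R^2<\infty$. Let $K$ be compact and let
$c>\max_Kb$. By Proposition~\ref{quadratic}, there is a closed ball $D\supset K$
about $o$ with $b>c$ on $\partial D$.

Since $\Ric_k>0$ outside a compact set, there are $s_0,\kappa>0$ such that
$\Ric_k\ge\kappa$ along $\gamma([s_0,s_0+1])$ for every ray $\gamma$ starting in
$D$. Fix $L\ge2(s_0+1)$ with $k/L\le\kappa/8$. Let $B>0$ bound $|\sec|$ within
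distance $L$ of $D$.

Given $x\in D$, choose a horofunction $f$ with $f(x)=b(x)$, and a ray $\gamma$
from $x$ with $f(\gamma(s))=f(x)+s$. For small $\xi\in T_xM$, let $\ell(\xi)$ be
the length of the curve
\[
s\mapsto\exp_{\gamma(s)}\big((1-s/L)\xi_s\big),\qquad0\le s\le L,
\]
which joins $\exp_x\xi$ to $\gamma(L)$. Put $\phi_x(\exp_x\xi)=b(x)+L-\ell(\xi)$.
Then $\phi_x\le f\le b$, with equality at $x$. As before, these functions are
smooth on balls of a fixed radius, with uniformly bounded $C^3$ norms.

At $x$ we have $\nabla\phi_x=\gamma'(0)$. The second variation of length and
Lemma~\ref{tilt} give, for every $k$-plane $P$,
\[
\tr_P\Hess\phi_x\ge-\frac kL+\int_0^L(1-s/L)^2\tr_P\cR_s\,ds
\ge\frac\kappa8-BL\,|\nabla_P\phi_x|^2 .
\]
Hence $\psi(x,t)=b(x)-c+\kappa t/16$ is a $k$-subsolution on $D\times[0,t_1]$ for
every $t_1>0$. It is negative on $K\times\{0\}$ and positive on
$\partial D\times[0,t_1]$. For large $t_1$ it is positive on $D\times\{t_1\}$.
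The Handle Theorem completes the proof.
\end{proof}

\section{Topological Consequences}

\begin{theorem}\label{top}
Let $M$ be noncompact and exhausted by $(k-1)$-handlebodies, as in
Theorems~\ref{growth} and~\ref{positive}. Then:
\begin{enumerate}
\item $H_i(M)=0$ for $i\ge k$ with any coefficients, including local ones, and
$H_{k-1}(M;\mathbb Z)$ is torsion free.
\item $M$ has the $i$-spheres to infinity property for $1\le i\le n-k$.
\item If $k\le n-2$, then $M$ has one end, and it has arbitrarily small
connected neighborhoods of infinity $W$ for which $\pi_1(W)\to\pi_1(M)$ is an
isomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
A $(k-1)$-handlebody $H$ has the homotopy type of a complex of dimension at most
$k-1$, so (1) holds for $H$. It passes to increasing unions.

Given a compact set $K$, choose $H$ enclosing it, and let $W=M\setminus\inte H$.
Turning the handles upside down, we obtain $M$ from $W$ by attaching handles of
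index at least $n-k+1$. A ray $\gamma$ eventually stays in $W$. By cellular
approximation, for $i\le n-k$, any $i$-sphere based at $\gamma(r)\in W$ can be
deformed into $W$ with its base point fixed. This proves (2).

If $k\le n-2$, the handles attached to $W$ have index at least three. They
change neither the set of components nor the fundamental group, which proves
(3).
\end{proof}

For $k=n-1$ and positive Ricci curvature, (1) and (2) recover the results of
\cite{ShSo} and \cite{So} quoted at the start. The next case reads as follows.

\begin{corollary}\label{codimtwo}
Let $M^n$, $n\ge4$, be complete and noncompact with $\Ric_{n-2}>0$. Then
$H_{n-2}(M)=0$ with any coefficients, $M$ has the $2$-spheres to infinity
property, and its fundamental group at infinity is isomorphic to $\pi_1(M)$. In
particular, $M$ is not a rank two vector bundle over a closed manifold. If
$n\ge5$ and $M$ is contractible, then $M$ is diffeomorphic to $\RR^n$.
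\end{corollary}

\begin{proof}
Combine Theorems~\ref{positive} and~\ref{top}. A rank two bundle over a closed
manifold has $H_{n-2}(\,\cdot\,;\mathbb Z/2)\neq0$. For the last statement, a
contractible open manifold of dimension $n\ge5$ which is simply connected at
infinity is diffeomorphic to $\RR^n$ \cite{Sta}.
\end{proof}

Theorem~\ref{growth} also relates the growth of the fundamental group to the
homology of the universal cover.

\begin{corollary}
Let $M$ be noncompact with $\Ric_k\ge0$, and suppose that its universal cover
has $H_j(\tilde M)\ne0$ for some $j\ge k$. Then every finitely generated subgroup
of $\pi_1(M)$ has polynomial growth of degree at most $n-j-1$.
\end{corollary}

\begin{proof}
Since $\tilde M$ is noncompact, $j\le n-1$. Also $\Ric_j\ge0$, so
Theorems~\ref{growth} and~\ref{top} give
$\vol B_R(\tilde o)=O(R^{n-j})$. We now count as in \cite{And}. Let $\nu(R)$ be
the number of deck transformations moving $\tilde o$ a distance at most $R$.
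Translating the part of a Dirichlet domain which lies in $B_R(\tilde o)$ shows
that $\nu(R)V(R)\le\vol B_{2R}(\tilde o)$. A complete noncompact manifold with
$\Ric\ge0$ has at least linear volume growth \cite{Yau}. So
$\nu(R)=O(R^{n-j-1})$. Finally, displacement is at most a constant times word
length.
\end{proof}

We close with two local consequences of the Tube Theorem. The first says that
small balls in a noncollapsed manifold carry no topology in degrees $\ge k$.

\begin{corollary}
For each $v>0$ there is $L=L(n,v)$ with the following property. If
$\Ric_k\ge-k$, $V(p,1)\ge v$ and $0<r\le1/L$, then $\bar B_r(p)$ is enclosed by a
$(k-1)$-handlebody in $B_{Lr}(p)$. In particular
$H_i(B_r(p))\to H_i(B_{Lr}(p))$ is zero for all $i\ge k$.
\end{corollary}

\begin{proof}
Take $K=\bar B_r(p)$, $\rho=r$ and $R=(L-1)r\le1$, with $L\ge3$. By volume
comparison, $\vol N_\rho(K)\le C(n)r^n$, and
$V(x,R)\ge V(p,R/2)\ge c(n)vR^n$ for $x\in K$. So Theorem~\ref{tube} applies once
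$\varepsilon(n)c(n)v(L-1)^k>C(n)$.
\end{proof}

The second bounds the filling radius of a $k$-cycle by its area. Let
$\mathcal H^k$ denote Hausdorff measure.

\begin{corollary}
There is $\varepsilon'(n)>0$ with the following property. Suppose that
$\Ric_k\ge-k/R^2$, and let $Z$ be the support of a Lipschitz singular $k$-cycle,
with any coefficients. If
\[
\mathcal H^k(Z)<\varepsilon'(n)\min_{p\in Z}V(p,R)/R^{n-k},
\]
then the cycle bounds in $N_R(Z)$. In particular, if $\Ric_k\ge0$ and
$V(p,R)\ge vR^n$ for all $p$ and $R$, then the cycle bounds in $N_R(Z)$ as soon
as $R^k>\mathcal H^k(Z)/(\varepsilon'(n)v)$.
\end{corollary}

\begin{proof}
For a Lipschitz image of a compact subset of $\RR^k$, the Minkowski content
equals the Hausdorff measure \cite[3.2.39]{Fed}. Applying this in small charts
gives
\[
\limsup_{\rho\to0}\ \rho^{k-n}\vol N_\rho(Z)\le C(n)\,\mathcal H^k(Z).
\]
Put $\varepsilon'=\varepsilon/C(n)$. By Theorem~\ref{tube} with small $\rho$, the
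set $Z$ lies in a $(k-1)$-handlebody $H\subset N_R(Z)$, and $H_k(H)=0$.
\end{proof}

\begin{thebibliography}{PanWei}

\bibitem[AmSo]{AmSo} L. Ambrosio and H. M. Soner, \emph{Level set approach to
mean curvature flow in arbitrary codimension.} J. Differential Geom. 43 (1996),
693--737.

\bibitem[And]{And} M. Anderson, \emph{On the topology of complete manifolds of
nonnegative Ricci curvature.} Topology 29 (1990), 41--55.

\bibitem[BNS]{BNS} E. Bru\`e, A. Naber and D. Semola, \emph{Fundamental groups
and the Milnor conjecture.} Ann. of Math. 201 (2025), 225--289.

\bibitem[ChMa]{ChMa} H. Chen and L. Ma, \emph{Non-negative second intermediate
Ricci curvature and the smooth topology of open manifolds.} arXiv:2612.49800.

\bibitem[Fed]{Fed} H. Federer, \emph{Geometric Measure Theory.} Springer, 1969.

\bibitem[GrMy]{GrMy} D. Gromoll and W. Meyer, \emph{On complete open manifolds
of positive curvature.} Ann. of Math. 90 (1969), 75--90.

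\bibitem[LiYau]{LiYau} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the
Schr\"odinger operator.} Acta Math. 156 (1986), 153--201.

\bibitem[PanWei]{PanWei} J. Pan and G. Wei, \emph{Examples of open manifolds
with positive Ricci curvature and non-proper Busemann functions.} Amer. J. Math.
(2026).

\bibitem[ReZa]{ReZa} P. Reiser and M. Zarei, \emph{Local topology of Riemannian
manifolds with lower intermediate Ricci curvature bounds.} arXiv:2609.10268.

\bibitem[SC]{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on
Riemannian manifolds.} J. Differential Geom. 36 (1992), 417--450.

\bibitem[Sha]{Sha} J.-P. Sha, \emph{$p$-convex Riemannian manifolds.} Invent.
Math. 83 (1986), 437--447.

\bibitem[Shen]{Shen} Z. Shen, \emph{On complete manifolds of nonnegative
$k$th-Ricci curvature.} Trans. Amer. Math. Soc. 338 (1993), 289--310.

\bibitem[ShSo]{ShSo} Z. Shen and C. Sormani, \emph{The codimension one homology
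of a complete manifold with nonnegative Ricci curvature.} Amer. J. Math. 123
(2001), 515--524.

\bibitem[So]{So} C. Sormani, \emph{On loops representing elements of the
fundamental group of a complete manifold with nonnegative Ricci curvature.}
Indiana Univ. Math. J. 50 (2001), 1867--1883.

\bibitem[Sta]{Sta} J. Stallings, \emph{The piecewise-linear structure of
Euclidean space.} Proc. Cambridge Philos. Soc. 58 (1962), 481--488.

\bibitem[Wu]{Wu} H. Wu, \emph{Manifolds of partially positive curvature.}
Indiana Univ. Math. J. 36 (1987), 525--548.

\bibitem[WuYan]{WuYan} N. Wu and Z. Yan, \emph{Pr\"ufer $2$-group and Milnor's
conjecture on fundamental groups.} arXiv:2608.15505.

\bibitem[Yau]{Yau} S.-T. Yau, \emph{Some function-theoretic properties of
complete Riemannian manifold and their applications to geometry.} Indiana Univ.
Math. J. 25 (1976), 659--670.

\end{thebibliography}
\end{document}
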